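\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Mp}{\mathcal M^{+}}
\newcommand{\Mm}{\mathcal M^{-}}
\newcommand{\rr}{\mathfrak r}
\newcommand{\Reg}{\mathcal R}

\title[ABP and Harnack inequalities under Ricci bounds]{ABP and Harnack inequalities on noncollapsed manifolds with bounded Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the elliptic and parabolic Krylov--Safonov Harnack inequalities for nondivergence operators on manifolds with bounded Ricci curvature and noncollapsed volume. The ellipticity ratio is arbitrary, and the constants depend neither on the sectional curvature nor on the injectivity radius. On Ricci-flat manifolds with Euclidean volume growth the inequalities hold at every scale. There we also obtain the Alexandrov--Bakelman--Pucci (ABP) inequality, the Liouville theorem, and a bound for the dimension of the spaces of solutions with polynomial growth.

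Impera, Pigola, Rimoldi and Veronelli localized the ABP method to the part of a manifold where the curvature is favorable. In a similar spirit, we confine the contact points to the region where the regularity scale is large. This is done with a bounded supersolution whose source is a negative power of that scale. The supersolution is constructed by induction on the volume ratio, using the conical structure of the limit spaces.
\end{abstract}

\maketitle

\section{Introduction}

The Harnack inequality of N.V. Krylov and M.V. Safonov \cite{KS} is the basis of the regularity theory for elliptic equations in nondivergence form. On a Riemannian manifold $(M^n,g)$, $n\ge2$, the relevant operators are
\begin{equation}\label{e:L}
Lu=\tr(A\,\nabla^2u),\qquad I\le A\le\kappa I,
\end{equation}
where $A$ is a measurable field of symmetric endomorphisms and $\kappa\ge1$ is a constant. We denote by $\Mp u$ and $\Mm u$ the Pucci operators, that is, the pointwise supremum and infimum of $Lu$ over all such $A$. The problem is to find geometric conditions under which every nonnegative solution of $Lu=0$ in a ball $B_{2R}(o)$ satisfies
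\begin{equation}\label{e:harnack0}
\sup_{B_R(o)}u\le C\inf_{B_R(o)}u
\end{equation}
with a controlled constant. If $C$ is independent of $R$, then \eqref{e:harnack0} implies the Liouville property: nonnegative entire solutions are constant.

For operators in divergence form the Ricci curvature is all that matters. S.T. Yau \cite{Yau} treated the Laplacian on manifolds with $\Ric\ge0$, and L. Saloff-Coste \cite{SC} treated all uniformly elliptic operators in divergence form under a lower Ricci bound. These proofs rest on the Bochner formula or on integration by parts, and neither tool applies to \eqref{e:L}.

The nondivergence theory on manifolds begins with X. Cabr\'e \cite{Cabre}, who proved \eqref{e:harnack0} with $C=C(n,\kappa)$, along with an ABP inequality, when the \emph{sectional} curvature is nonnegative. He touches $u$ from below with the paraboloids $-d_p^2/2$, where $d_p=\dist(p,\cdot)$, and applies the area formula to the map $z\mapsto\exp_z\nabla u(z)$, which sends each contact point to the vertex $p$. Seick Kim \cite{Kim} observed that the argument works when both $\Delta d_p\le(n-1)/d_p$ and $Ld_p\le a/d_p$. Y. Wang and X. Zhang \cite{WZ} obtained an ABP measure estimate for the Laplacian under a lower Ricci bound, since extended to metric measure spaces by B.-X. Han \cite{Han}. Their Harnack inequality for general operators, however, requires a lower bound on the sectional curvature. The parabolic inequalities of \cite{KKL} assume Kim's condition, and those of \cite{KL} assume a sectional bound, as do the recent estimates for fully nonlinear equations in \cite{JL}. In \cite{SKim} the sectional bound is replaced by a lower bound for $\Mm$ applied to the operators $\mathrm{Rm}(\cdot,e)e$. When $\kappa>1$ and the Ricci curvature is bounded, this again amounts to a bound on the full curvature tensor. One can also work in harmonic coordinates, as in \cite{Bis}, but then the constants depend on the harmonic radius.

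These results leave open the case of Einstein metrics. They give no estimate which survives when noncollapsed Einstein metrics degenerate, and no Liouville theorem for general operators \eqref{e:L} on Ricci-flat manifolds with positive asymptotic volume ratio
\[
\mathrm{AVR}(M):=\lim_{r\to\infty}\frac{\vol(B_r(o))}{\omega_nr^n},
\]
$\omega_n$ being the volume of the unit ball of $\mathbb R^n$. Indeed, a Ricci-flat manifold with nonnegative sectional curvature is flat. We settle both problems, assuming only that $(M,g)$ is complete and that
\begin{equation}\label{e:H}
|\Ric|\le R^{-2}\ \text{ on }M,\qquad \vol(B_R(o))\ge v\,\omega_nR^n
\end{equation}
for some $o\in M$ and $R,v>0$. If $\Ric=0$ and $\mathrm{AVR}(M)\ge v$, then \eqref{e:H} holds for every $o$ and $R$.

A localization related to ours appears in the work of D. Impera, S. Pigola, M. Rimoldi and G. Veronelli \cite{IPRV} on isoperimetric inequalities. They showed that the ABP method, in the form given by S. Brendle \cite{Brendle}, tolerates a region of uncontrolled curvature. It suffices that the transport geodesics which avoid that region reach a definite amount of volume. They arrange this by means of an auxiliary supersolution and of the structure of the asymptotic cone. Our proof of the ABP inequality follows a similar principle. In Cabr\'e's argument the sectional curvature is needed only to bound $\nabla^2d_p^2$ from above at the contact point, and this bound is local. So it is enough that the transport geodesics \emph{start} outside the bad region. The new difficulty is that our bad region is not a fixed compact set: it can appear at every location and at every scale.

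To describe it, define the \emph{regularity scale} $\rr(x)$ as the supremum of the radii $r$ such that $B_r(x)$ is the domain of a smooth chart in which
\begin{equation}\label{e:chart}
\tfrac12\delta_{jk}\le g_{jk}\le2\delta_{jk},\qquad r|\partial g|\le1.
\end{equation}
The function $\rr$ is either $1$-Lipschitz or identically $+\infty$. Assumption \eqref{e:H} gives no positive lower bound for it. Throughout the paper we set
\[
\gamma:=\frac1{4\kappa},\qquad V:=\rr^{-1-\gamma}.
\]
The main ingredient is the following result.

\begin{theorem}\label{th:barrier}
There exist $s_0,K_0>0$, depending only on $n,\kappa,v$, with the following property. Let $(M^n,g)$ be complete and satisfy \eqref{e:H}. Then for every $x\in B_{2R}(o)$ and $0<s\le s_0R$ there is $\Phi\in C^2(B_s(x))$ such that
\[
0\le\Phi\le K_0\,s^{1-\gamma},\qquad \Mp\Phi\le-\rr^{-1-\gamma}.
\]
\end{theorem}

What matters is that the exponent $1+\gamma$ exceeds $1$. On a ball of radius comparable to $\rr$, the source $\rr^{-1-\gamma}$ bends a function by about $\rr^{1-\gamma}$, while a Lipschitz function varies by at most a multiple of $\rr$. Hence, once $\Phi$ is added to a supersolution, no paraboloid can touch it where $\rr$ is small. Applying the ABP method to the contact set so obtained, we get the following inequality. Here and below, $f$ denotes a nonnegative function in $L^n$.

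\begin{theorem}\label{th:ABP}
Let $(M^n,g)$ be complete and Ricci-flat, with $\mathrm{AVR}(M)\ge v>0$. Let $\Omega\subset M$ be a bounded open set and let $u\in C^2(\Omega)\cap C(\overline\Omega)$ satisfy $\Mp u\ge-f$. Then
\[
\sup_\Omega u\le\sup_{\partial\Omega}u+C\vol(\Omega)^{1/n}\|f\|_{L^n(\Omega)},\qquad C=C(n,\kappa,v).
\]
\end{theorem}

The same localization leads to our main theorem.

\begin{theorem}\label{th:harnack}
Let $(M^n,g)$ be complete and satisfy \eqref{e:H}. Let $u\in C^2(B_{2R}(o))$ be nonnegative, with $\Mm u\le f$ and $\Mp u\ge-f$. Then
\begin{equation}\label{e:harnack}
\sup_{B_R(o)}u\le C\Big(\inf_{B_R(o)}u+R\,\|f\|_{L^n(B_{2R}(o))}\Big),\qquad C=C(n,\kappa,v).
\end{equation}
\end{theorem}

The two differential inequalities hold whenever $|Lu|\le f$ for some $L$ as in \eqref{e:L}, so classical solutions of fully nonlinear uniformly elliptic equations are covered too. Theorem \ref{th:parabolic} below is the parabolic counterpart. Unlike in Cabr\'e's theorem, the volume assumption cannot be removed, even for Ricci-flat metrics; see Example \ref{ex:TY}. At large scales we obtain the following consequence.

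\begin{corollary}\label{co:liouville}
Let $(M^n,g)$ be complete and Ricci-flat, with $\mathrm{AVR}(M)\ge v>0$, and let $L$ be as in \eqref{e:L}. Then every nonnegative $u\in C^2(M)$ with $Lu=0$ is constant. Moreover, for $d\ge1$, the solutions $u\in C^2(M)$ of $Lu=0$ with $|u|=O(\dist(o,\cdot)^d)$ at infinity form a space of dimension at most $C(n,\kappa,v)\,d^{\,n-1}$.
\end{corollary}

On a single asymptotically locally Euclidean space, the Liouville property can be deduced from the Euclidean theory by going around large annuli. This is no longer possible when the tangent cone at infinity has singular rays, as for the Calabi--Yau metrics of \cite{Joyce,YLi,Sz}. Nor does it suffice to know that the bad region has small volume. In the charts \eqref{e:chart} the operator $L$ has a drift of size $\rr^{-1}$, and the ABP inequality asks for a drift in $L^n$. The estimates of J. Cheeger and A. Naber \cite{CN15} bound $\rr^{-1}$ in $L^q$ only for $q<4$, and this range is optimal. We use instead the fact that the worst points of a limit space form a Euclidean factor, whose distance function is convex.
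\medskip

Section \ref{sec:contact} contains the local estimate which pushes contact points away from small regularity scales, and Example \ref{ex:TY}. In Section \ref{sec:prelim} we collect what we need about limits of noncollapsed manifolds. Theorem \ref{th:barrier} is proved in Section \ref{sec:barrier}. In Section \ref{sec:harnack} we deduce Theorems \ref{th:ABP} and \ref{th:harnack} and Corollary \ref{co:liouville}, and we close with the parabolic Harnack inequality.

\section{Pushing contact points into the regular region}\label{sec:contact}

In this section $(M,g)$ is any complete manifold, and constants depend only on $n$ and $\kappa$. We will often use that $\Mm(-u)=-\Mp u$ and
\[
\Mm u+\Mm w\le\Mm(u+w)\le\Mm u+\Mp w .
\]
If $\chi$ is smooth, concave and nondecreasing, then $\Mm(\chi\circ u)\le\chi'(u)\Mm u$. We fix one such function with $\chi(0)=0$, $\chi'\le1$, and $\chi=1/4$ on $[1/2,\infty)$.

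Let $0<t\le\rr(y)/2$, and let $\xi$ be a chart on $B_t(y)$ satisfying \eqref{e:chart} with $r=t$ and $\xi(y)=0$. Then $|\xi|<2t$ and, by completeness, the image of $\xi$ contains the closed Euclidean ball of radius $t/2$. In this chart each operator \eqref{e:L} reads
\begin{equation}\label{e:local}
L=a^{jk}\partial_j\partial_k+b^k\partial_k,\qquad \tfrac12I\le(a^{jk})\le2\kappa I,\qquad|b|\le C/t .
\end{equation}
Given $u\in C^2$, we have $\Mm u=Lu$ for a suitable measurable $A$. Likewise, if $\Mm u\le f$ and $\Mp u\ge-f$, then $|Lu|\le f$ for a suitable $A$. Therefore the Euclidean ABP, weak Harnack and Harnack inequalities \cite[Theorems 9.1, 9.20 and 9.22]{GT} apply in these charts, with scale-invariant constants.

\begin{lemma}\label{lem:local}
Let $0<t\le\rr(y)/2$ and $a,m\ge0$. Suppose that $w\in C^2(B_t(y))$ satisfies $\Mm w\le f-m$ and $w\ge w(y)-a$. Then
\[
m\,t^2\le C\big(a+t\|f\|_{L^n(B_t(y))}\big).
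\]
\end{lemma}

\begin{proof}
Choose $L$ with $Lw=\Mm w$. By \eqref{e:local} we have $L|\xi|^2\le C_1$, so that $L(w+m|\xi|^2/C_1)\le f$. The Euclidean ABP inequality on $\{|\xi|\le t/2\}$ gives
\[
w(y)\ge w(y)-a+\frac{mt^2}{4C_1}-Ct\|f\|_{L^n(B_t(y))}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:contact}
Let $\epsilon,\Lambda>0$ and let $w\in C^2(B_s(z))$ satisfy
\[
\Mm w\le f-\epsilon V,\qquad w\ge w(z)-\Lambda\dist(z,\cdot).
\]
Then
\[
\rr(z)\ge\min\Big\{s,\ c\Big(\frac{\epsilon}{\Lambda+\|f\|_{L^n(B_s(z))}}\Big)^{1/\gamma}\Big\}.
\]
\end{lemma}

\begin{proof}
Suppose that $\rr(z)<s$ and set $t=\rr(z)/2$. On $B_t(z)$ we have $\rr\le3t$. Lemma \ref{lem:local}, with $m=\epsilon(3t)^{-1-\gamma}$ and $a=\Lambda t$, yields $\epsilon t^{-\gamma}\le C(\Lambda+\|f\|_{L^n})$.
\end{proof}

We shall also need the solvability of the Dirichlet problem. Let $\Omega\Subset M$ be a connected smooth domain with nonempty boundary, and let $h\ge0$ be smooth on $\overline\Omega$. Then there is a nonnegative $\Psi\in C^2(\Omega)\cap C(\overline\Omega)$ with
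\begin{equation}\label{e:dirichlet}
\Mp\Psi=-h\ \text{ in }\Omega,\qquad\Psi=0\ \text{ on }\partial\Omega .
\end{equation}
This is a standard consequence of the Evans--Krylov theory. In a local orthonormal frame, $\Mp$ is the supremum of countably many linear operators with uniformly smooth coefficients. Thus \cite[Theorem 17.18]{GT} gives classical solutions in small coordinate balls, with interior $C^{2,\alpha}$ estimates, and Perron's method applies. The zero function is a subsolution. A positive supersolution is $C-e^{\lambda\varphi}$, where $\varphi>0$ has no critical points in $\overline\Omega$ and $\lambda$, $C$ are large. The usual barriers give the boundary values.

The next example shows the role of the volume assumption.

\begin{example}\label{ex:TY}{\rm
Let $(M^4,g)$ be a Ricci-flat Tian--Yau space \cite{TY}, the complement of a smooth anticanonical curve in a del Pezzo surface. By \cite{Hein} and \cite[Section 3]{HSVZ}, at infinity $g$ approaches a model
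\[
dr^2+r^{2/3}g_{\mathbb T^2}+r^{-2/3}\vartheta^2
\]
faster than any power of $r$, together with its derivatives. Here $\vartheta$ is a multiple of a connection form on a circle bundle over a flat torus. The eigenvalues of $\nabla^2(r^2/2)$ therefore tend to $1,\frac13,\frac13,-\frac13$. Take $\kappa=6$, and let $u$ be a positive smooth function equal to $r^2$ near infinity. Then $\Mm u<0<\Mp u$ outside a compact set, so $u$ satisfies the hypotheses of Theorem \ref{th:harnack} with a bounded, compactly supported $f$. The left side of \eqref{e:harnack} grows like $R^2$, whereas the bracket on the right is $O(R)$. The inequality still fails if the factor $R$ is replaced by $R^2\vol(B_{2R}(o))^{-1/4}$, as in \cite{Cabre}, since this factor is $O(R^{5/3})$.
}\end{example}

\section{Geometric preliminaries}\label{sec:prelim}

Let $v\in(0,1]$. A sequence of complete pointed $n$-manifolds $(M_i,g_i,x_i)$ will be called a \emph{$v$-sequence} if
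\[
\sup_{M_i}|\Ric|\to0,\qquad\liminf_{i\to\infty}\vol(B_T(x_i))\ge v\,\omega_nT^n\quad\text{for every }T>0 .
\]
The Bishop--Gromov inequality has two consequences that we use repeatedly.
\begin{itemize}
\item If $(M_i,g_i,x_i)$ is a $v$-sequence and $s_i$, $\dist(x_i,y_i)$ are bounded, then $(M_i,s_i^{-2}g_i,y_i)$ is a $v$-sequence.
\item If $(M_i,g_i,o_i)$ satisfy \eqref{e:H} with $R=1$, and if $x_i\in B_2(o_i)$ and $s_i\to0$, then $(M_i,s_i^{-2}g_i,x_i)$ is a $v'$-sequence for some $v'=v'(n,v)>0$.
\end{itemize}
We also use diagonal sequences. If $v_j\to v$ and a $v_j$-sequence is given for each $j$, then choosing a sufficiently late term from each of them produces a $v$-sequence.

After passing to a subsequence, a $v$-sequence converges in the pointed Gromov--Hausdorff sense to a proper length space $(X,x)$. We write
\[
\Theta(y,t)=\frac{\mathcal H^n(B_t(y))}{\omega_nt^n},\qquad\Theta(y)=\lim_{t\to0}\Theta(y,t),
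\]
and we let $\Reg\subset X$ be the set of regular points, where the tangent cones are Euclidean. The next lemma lists the known properties of $X$ on which we rely.

\begin{lemma}\label{lem:limits}
Let $(X,x)$ be the limit of a $v$-sequence, and let $y_i\in M_i$ converge to $y\in X$.
\begin{enumerate}
\item We have $\vol(B_t(y_i))\to\mathcal H^n(B_t(y))$. The function $\Theta(y,\cdot)$ is nonincreasing, with values in $[v,1]$. If $v=1$, then $X=\mathbb R^n$ and $\rr(y_i)\to\infty$.
\item The set $\Reg$ is open and dense, and $\dim_{\mathcal H}(X\setminus\Reg)\le n-2$. It is a smooth Riemannian manifold, and on its compact subsets the metrics converge in $C^{1,\alpha}$. If $y\in\Reg$, then $\liminf\rr(y_i)>0$. If $\rr(y_i)\ge\sigma$ for all $i$, then $B_\sigma(y)\subset\Reg$.
\item Any two points of $\Reg$ are joined by curves in $\Reg$ whose length is arbitrarily close to their distance.
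\item Let $v<1$ and $Z=\{z\in X:\Theta(z)=v\}$. Then $Z\cap\Reg=\emptyset$. If $Z$ is nonempty, then $X=\mathbb R^k\times\mathrm{Cone}(Y)$ with $0\le k\le n-2$, and $Z=\mathbb R^k\times\{\text{vertex}\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Items (1) and (2) combine volume convergence \cite{Colding,CC97} with Anderson's $\epsilon$-regularity theorem \cite{An}; see \cite[Sections 5--7]{CC97}. For the last assertion of (2), the charts \eqref{e:chart} converge to a chart with a Lipschitz metric, whose tangent cones are Euclidean. Item (3) follows from \cite[Section 3]{CC00}; in fact $\Reg$ is convex \cite{CoN}.

As for (4), we have $\Theta=1$ on $\Reg$. If $z\in Z$, then $\Theta(z,\cdot)$ is constant, so $X$ is a metric cone with vertex $z$ by \cite{CC96}. Write $X=\mathbb R^k\times\mathrm{Cone}(Y)$ with $z=(0,\text{vertex})$ and $k$ maximal. By the cone-splitting principle \cite{CN13}, a vertex outside $\mathbb R^k\times\{\text{vertex}\}$ would produce a further Euclidean factor. Hence $Z\subset\mathbb R^k\times\{\text{vertex}\}$, and equality holds by translation invariance. Finally $k\le n-2$ by (2).
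\end{proof}

In the situation of (4), let $\zeta:X\to\mathbb R^k$ be the projection and let $\rho=\dist(\cdot,Z)$. These functions are smooth on $\Reg$, where
\[
\nabla^2\zeta=0,\qquad\nabla^2\rho=\rho^{-1}\big(g-|d\zeta|^2-d\rho^2\big).
\]
Set $\beta:=1-2\gamma$, so that $\kappa(1-\beta)=1/2$. Then
\begin{equation}\label{e:bessel}
\Mm(\rho^\beta)=\beta\rho^{\beta-2}\big(n-k-1-\kappa(1-\beta)\big)\ge\frac\beta2\,\rho^{\beta-2}\qquad\text{on }\Reg .
\end{equation}

We record two quantitative consequences of Lemma \ref{lem:limits}.

\begin{lemma}\label{lem:regular point}
There is $c_0=c_0(n,v)\in(0,1/4)$ such that, along any $v$-sequence and for all large $i$, the ball $B_{1/4}(x_i)$ contains a point where $\rr\ge2c_0$.
\end{lemma}

\begin{proof}
Otherwise there is a diagonal $v$-sequence with $\sup_{B_{1/4}(x_i)}\rr\to0$. This contradicts the density of $\Reg$.
\end{proof}

\begin{lemma}\label{lem:chain}
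For every $\sigma_1>0$ there are $s_1,\sigma_2>0$, depending on $n,v,\sigma_1$, such that the following holds. Assume \eqref{e:H} with $R=1$, and let $x\in B_2(o)$ and $s\le s_1$. Then any two points of $B_{s/4}(x)$ where $\rr\ge\sigma_1s$ are joined by a curve in $B_{3s/4}(x)$, of length at most $s$, along which $\rr\ge\sigma_2s$.
\end{lemma}

\begin{proof}
Take a sequence of counterexamples with $s\to0$ and $\sigma_2\to0$, and rescale so that $s=1$. We obtain a $v'$-sequence, and the two points subconverge to regular points of $\overline{B_{1/4}(x)}\subset X$. By Lemma \ref{lem:limits} (3) these are joined in $\Reg$ by a curve of length less than $3/5$, which must lie in $B_{3/5}(x)$. By Lemma \ref{lem:limits} (2) this curve can be transplanted to $M_i$ for large $i$, with $\rr$ bounded below along it. This is a contradiction.
\end{proof}

\section{Supersolutions under two-sided Ricci bounds}\label{sec:barrier}

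In this section we prove Theorem \ref{th:barrier}. Consider the scale-invariant quantity
\[
K(x,s):=\inf\Big\{s^{\gamma-1}\sup\Phi\ :\ \Phi\in C^2(B_s(x)),\ \Phi\ge0,\ \Mp\Phi\le-V\Big\}\in[0,\infty].
\]
Below the regularity scale it is bounded:
\begin{equation}\label{e:small scale}
K(x,s)\le C(n,\kappa)\qquad\text{if }s\le\rr(x)/2 .
\end{equation}
Indeed, in this case $V\le s^{-1-\gamma}$ on $B_s(x)$. By \eqref{e:local} we may then take $\Phi=Cs^{1-\gamma}(e^{2\lambda}-e^{\lambda\xi^1/s})$ with $\lambda$ and $C$ large.

We say that $v\in(0,1]$ is \emph{good} if $\limsup K(x_i,1)<\infty$ along every $v$-sequence.

\begin{proposition}\label{prop:good}
Every $v\in(0,1]$ is good.
\end{proposition}

\begin{proof}[Proof (of Theorem \ref{th:barrier})]
We may take $R=1$. If the theorem were false, we would find manifolds satisfying \eqref{e:H}, points $x_i\in B_2(o_i)$ and radii $s_i\to0$ with $K(x_i,s_i)\to\infty$. The rescaled manifolds form a $v'$-sequence, contradicting Proposition \ref{prop:good}.
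\end{proof}

We prove Proposition \ref{prop:good} by induction on the density, a scheme familiar from geometric regularity theory. The value $v=1$ is good, by Lemma \ref{lem:limits} (1) and \eqref{e:small scale}. By a diagonal argument, the values which are not good form a closed subset of $(0,1]$. Suppose that this set is nonempty, and let $v_*\in(0,1)$ be its maximum. We shall show that $v_*$ is good, which is absurd.

From now on, $c_0$ is the constant of Lemma \ref{lem:regular point} for $v=v_*$. Given a convergent $v_*$-sequence, $Z$ denotes the set $\{\Theta=v_*\}$ in the limit. Away from $Z$, the maximality of $v_*$ provides supersolutions.

\begin{lemma}\label{lem:off Z}
If $y_i\to y\in X\setminus Z$, then $\limsup_iK(y_i,s)<\infty$ for all sufficiently small $s>0$.
\end{lemma}

\begin{proof}
Suppose that this fails for a sequence $s_j\to0$. Note that $\Theta(y,Ts_j)\to\Theta(y)$ for every $T$. By volume convergence we can therefore choose $i_j$ so that $K(y_{i_j},s_j)\ge j$ and $(M_{i_j},s_j^{-2}g_{i_j},y_{i_j})$ is a $\Theta(y)$-sequence. But $\Theta(y)>v_*$ is good.
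\end{proof}

In the next two lemmas we consider a convergent $v_*$-sequence, a radius $T>0$, and functions
\begin{equation}\label{e:ui}
u_i\in C^2(B_T(x_i)),\qquad u_i\ge0,\qquad\Mm u_i\le\epsilon_iV,\qquad\epsilon_i\to0 .
\end{equation}
As in the method of Barles and Perthame \cite{BP}, we introduce the lower limit
\[
u(y):=\inf\Big\{\liminf_{i\to\infty}u_i(y_i)\ :\ y_i\to y\Big\}\in[0,\infty].
\]
It is lower semicontinuous on $B_T(x)\subset X$. We first show that the singular points outside $Z$ do not obstruct the maximum principle.

\begin{lemma}\label{lem:removable}
Let $y\in B_T(x)\setminus Z$ be a point with $u(y)<\infty$.
\begin{enumerate}
\item If $u(y)=0$, then $u$ vanishes at regular points arbitrarily close to $y$.
\item Let $\psi$ be Lipschitz in a neighborhood of $y$. Suppose that $\psi$ is smooth and satisfies $\Mm\psi\ge c_1>0$ on the regular part of this neighborhood. Then $u-\psi$ does not have a local minimum at $y$.
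\end{enumerate}
\end{lemma}

\begin{proof}
In case (1) put $\psi=0$. In case (2) suppose that there is a local minimum at $y$, and add a constant to $\psi$ so that $\psi(y)=u(y)$. In both cases $u-\psi\ge0$ near $y$, with equality at $y$.

Along a subsequence there are $y_i\to y$ with $u_i(y_i)\to u(y)$; we keep the notation $u$ for the lower limit of the original sequence. Fix $s>0$ small. By Lemma \ref{lem:off Z} there are $b>0$ and, for large $i$, functions $\Phi_i$ on $B_{4s}(y_i)$ with $0\le\Phi_i\le b$ and $\Mp\Phi_i\le-V$. Choose $\Lambda$-Lipschitz functions $\psi_i$ on $B_{4s}(y_i)$ converging uniformly to $\psi$, with $\Lambda$ independent of $i$. They are obtained by transplanting $\psi$ on finer and finer finite nets and extending. In case (1) we take $\psi_i=0$ and $\Lambda=0$. By compactness and the definition of $u$,
\[
u_i-\psi_i\ge-o(1)\qquad\text{uniformly on }\overline{B_{3s}(y_i)}.
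\]

Set $\mu=2b/s$, fix $\epsilon>0$, and put $w_i=u_i+\epsilon\Phi_i$. For large $i$ we have $\Mm w_i\le-\epsilon V/2$. Let $z_i$ be a minimum point of
\[
w_i-\psi_i+\epsilon\mu\dist(y_i,\cdot)
\]
on $\overline{B_{3s}(y_i)}$. This function is at most $\epsilon b+o(1)$ at $y_i$, and at least $2\epsilon b-o(1)$ outside $B_s(y_i)$. Hence $z_i\in B_s(y_i)$ for large $i$. Lemma \ref{lem:contact} now gives
\begin{equation}\label{e:sigma}
\rr(z_i)\ge\sigma:=\min\Big\{s,\ c\Big(\frac{\epsilon}{\Lambda+\epsilon\mu}\Big)^{1/\gamma}\Big\}.
\end{equation}
Passing to a further subsequence, $z_i\to z\in\overline{B_s(y)}$ and $B_\sigma(z)\subset\Reg$.

In case (1) we have $u(z)\le\epsilon b$, and $\sigma$ does not depend on $\epsilon$ because $\Lambda=0$. Letting $\epsilon\to0$ we find a regular point of $\overline{B_s(y)}$ where $u$ vanishes. As $s$ is arbitrarily small, (1) follows.

In case (2) set $t_i=\min\{\rr(z_i),s\}/2$. By \eqref{e:sigma} we may assume that $t_i\to t>0$, and then $B_{2t}(z)\subset\Reg$. Using the $C^{1,\alpha}$ convergence, we transplant $\psi$ to smooth functions $\hat\psi_i$ on $B_{t_i}(z_i)$ such that $\Mm\hat\psi_i\ge c_1/2$ and $\hat\psi_i-\psi_i\to0$ uniformly. On this ball, $\hat w_i=w_i-\hat\psi_i$ satisfies
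\[
\Mm\hat w_i\le-\frac{c_1}2-\frac\epsilon2V,\qquad \hat w_i\ge\hat w_i(z_i)-\epsilon\mu t_i-o(1).
\]
Lemma \ref{lem:local} with $m=c_1/2$ gives
\[
c_1t\le C\epsilon\mu .
\]
If $\epsilon$ is small, this forces $t<s/2$, so that $t_i=\rr(z_i)/2$ for large $i$. We may then apply the same lemma with $m=\frac\epsilon2(3t_i)^{-1-\gamma}$, and we obtain
\[
t^{-\gamma}\le C\mu .
\]
Since $C$, $c_1$ and $\mu$ do not depend on $\epsilon$, the last two displayed inequalities are incompatible when $\epsilon$ is small.
\end{proof}

Next we bound the rate at which $u$ can vanish along $Z$.

\begin{lemma}\label{lem:hopf}
Assume \eqref{e:ui}, and suppose that $u>0$ at some regular point of $B_{T/3}(x)$. Then there are $c>0$ and $t\in(0,T)$ such that, for each $\eta\in(0,1)$ and all sufficiently large $i$,
\[
u_i\ge c\,\eta^\beta\qquad\text{on }\{z\in B_t(x_i):\rr(z)\ge c_0\eta\}.
\]
\end{lemma}

\begin{proof}
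By scaling we may take $T=1$. We first claim that $u>0$ on $B_{1/3}(x)\setminus Z$. If not, by Lemma \ref{lem:removable} (1), $u$ vanishes at a regular point $y\in B_{1/3}(x)$. Let $y'\in B_{1/3}(x)$ be a regular point with $u(y')>0$. By Lemma \ref{lem:limits} (3) we can join $y$ to $y'$ by a curve in $\Reg\cap B_{3/4}(x)$. On a fixed neighborhood of the transplanted curves $\rr$ is bounded below, so $\Mm u_i\le o(1)$ there. Along a subsequence, $u_i(y_i)\to0$ for some $y_i\to y$. The weak Harnack inequality, applied in a finite chain of charts, shows that this subsequence tends to $0$ in measure near the curve. Hence $u(y')=0$, a contradiction.

If $x\notin Z$, then $u$ is bounded below by a positive constant near $x$, and the lemma follows. Suppose that $x\in Z$, and normalize $\zeta(x)=0$. For $|\zeta_0|\le1/16$ consider
\[
\psi=\rho^\beta-|\zeta-\zeta_0|^2\qquad\text{on}\qquad D=\{|\zeta-\zeta_0|\le1/8,\ \rho\le2t\}.
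\]
By \eqref{e:bessel} we can fix $t\le1/32$ so small that $(2t)^\beta\le1/64$ and $\Mm\psi\ge1$ on $D\cap\Reg$. The set $\{|\zeta|\le3/16,\ \rho=2t\}$ is a compact subset of $B_{1/3}(x)\setminus Z$, so $u\ge c_2$ on it for some $c_2>0$. Moreover $\psi\le1$ on $D$, and $\psi\le0$ where $\rho=0$ or $|\zeta-\zeta_0|=1/8$. A negative minimum of $u-c_2\psi$ on $D$ would therefore be a local minimum at a point outside $Z$, which Lemma \ref{lem:removable} (2) excludes. Thus $u\ge c_2\psi$ on $D$. Evaluating at $\zeta=\zeta_0$ and varying $\zeta_0$, we get
\[
u\ge c_2\rho^\beta\qquad\text{on }B_{2t}(x).
\]
Finally, by Lemma \ref{lem:limits} (2), any limit of points with $\rr\ge c_0\eta$ has $\rho\ge c_0\eta$. The lemma follows with $c=c_2c_0^\beta/2$.
\end{proof}

We apply Lemma \ref{lem:hopf} twice. The first application concerns the quantity
\[
P(x,s):=\inf\big\{w(x)\ :\ w\in C^2(B_s(x)),\ w\ge0,\ \Mm w\le0,\ w\ge1\text{ where }\rr\ge c_0s\big\}.
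\]
It is scale invariant and takes values in $[0,1]$. It equals $1$ when $c_0s\le\rr(x)$.

\begin{lemma}\label{lem:escape}
There is $p_0>0$ such that $\liminf P(x_i,1)>p_0$ along every $v_*$-sequence.
\end{lemma}

\begin{proof}
Otherwise there is a diagonal $v_*$-sequence with $P(x_i,1)<q_i$, where $q_i\in(0,1)$ and $q_i\to0$. We first select better centers and scales. Start from $(y,s)=(x_i,1)$. Whenever there are $z\in B_{2s}(y)$ and $s'\le s/2$ with $P(z,s')<q_i$, replace $(y,s)$ by $(z,s')$. The centers remain in $B_4(x_i)$, where $\rr$ has a positive lower bound, so the process stops. After recentering and rescaling we have a $v_*$-sequence, which we may assume convergent, such that
\begin{equation}\label{e:pick}
P(x_i,1)<q_i\le P(z,\eta)\qquad\text{for all }z\in B_2(x_i),\ \eta\le1/2 .
\end{equation}

Let $u_i$ be a competitor for $P(x_i,1)$ with $u_i(x_i)<q_i$. By Lemma \ref{lem:regular point}, $u_i\ge1$ on a ball of radius $c_0$ centered at a point of $B_{1/4}(x_i)$ where $\rr\ge2c_0$. So, along a subsequence, Lemma \ref{lem:hopf} applies with $T=1$ and provides $c$ and $t$. Fix $\eta<t/4$, and set $a=c\eta^\beta$ and $J=\lfloor t/(2\eta)\rfloor$. For large $i$ and $0\le j\le J$ define
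\[
m_j=\min\Big\{a,\ \inf_{B_{t-j\eta}(x_i)}u_i\Big\}.
\]
If $j<J$, $m_j<a$ and $z\in B_{t-(j+1)\eta}(x_i)$, then $(u_i-m_j)/(a-m_j)$ is a competitor for $P(z,\eta)$. By \eqref{e:pick}, $u_i(z)\ge m_j+q_i(a-m_j)$. Therefore
\[
a-m_{j+1}\le(1-q_i)(a-m_j),
\]
and this also holds when $m_j=a$. Since $m_0\ge0$, we deduce that
\[
q_i>u_i(x_i)\ge m_J\ge a\big(1-(1-q_i)^J\big).
\]
Dividing by $q_i$ and letting $i\to\infty$ gives
\[
1\ge aJ\ge\frac{ct}4\,\eta^{\beta-1}.
\]
As $\beta<1$, this fails for small $\eta$.
\end{proof}

The second application of Lemma \ref{lem:hopf} completes the induction.

\begin{proof}[Proof (of Proposition \ref{prop:good})]
Since $v_*$ is not good, there is a $v_*$-sequence with $K(x_i,1)>Q_i$ and $Q_i\to\infty$. We select centers and scales as in the previous proof; this time the process stops because of \eqref{e:small scale}. We may thus assume that
\begin{equation}\label{e:pick2}
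K(x_i,1)>Q_i\ge K(z,\eta)\qquad\text{for all }z\in B_2(x_i),\ \eta\le1/2 .
\end{equation}
In particular $\rr$ is finite on $M_i$, so $V$ is positive and continuous. Choose a smooth function $h_i$ with $V\le h_i\le2V$, and a connected smooth domain $\Omega_i$ with $B_1(x_i)\subset\Omega_i\Subset B_2(x_i)$. Its boundary is nonempty for large $i$, because the diameter of $M_i$ diverges. Let $\Psi_i$ solve \eqref{e:dirichlet} with these data, and let $y_i$ be a maximum point of $\Psi_i$. Since $\Psi_i$ is a competitor for $K(x_i,1)$,
\[
H_i:=\Psi_i(y_i)>Q_i .
\]

With $\chi$ as in Section \ref{sec:contact}, define $u_i=\chi(1-\Psi_i/H_i)$ in $\Omega_i$ and $u_i=1/4$ elsewhere. Then
\[
u_i\in C^2(M_i),\qquad u_i\ge0,\qquad u_i(y_i)=0,\qquad\Mm u_i\le\frac{2}{H_i}V,
\]
and $u_i=1/4$ outside $B_4(y_i)$. A subsequence of $(M_i,g_i,y_i)$ converges to an unbounded space, which has a regular point at distance between $4$ and $6$ from the base point. Hence Lemma \ref{lem:hopf} applies with base points $y_i$ and $T=18$. Let $c$ and $t$ be the resulting constants.

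Fix $\eta<\min\{t,1/2\}$. By \eqref{e:pick2} there is $\Phi_i$ on $B_\eta(y_i)$ with $0\le\Phi_i\le2Q_i\eta^{1-\gamma}$ and $\Mp\Phi_i\le-V$. The function $w_i=u_i+2\Phi_i/H_i$ is nonnegative and satisfies
\[
\Mm w_i\le0,\qquad w_i(y_i)\le4\eta^{1-\gamma}.
\]
For large $i$ we also have $w_i\ge c\eta^\beta$ at the points of $B_\eta(y_i)$ where $\rr\ge c_0\eta$. Consequently
\[
P(y_i,\eta)\le\frac4c\,\eta^{1-\gamma-\beta}=\frac4c\,\eta^\gamma .
\]
On the other hand, $(M_i,\eta^{-2}g_i,y_i)$ is a $v_*$-sequence, so $P(y_i,\eta)>p_0$ for large $i$ by Lemma \ref{lem:escape}. Since $c$ and $p_0$ do not depend on $\eta$, we reach a contradiction by taking $\eta$ small.
\end{proof}

\begin{remark}{\rm
The exponent $\gamma$ is explicit and does not depend on $v$. The constants $s_0$ and $K_0$ come from compactness arguments and are not effective.
}\end{remark}

\section{Nondivergence equations on noncollapsed manifolds}\label{sec:harnack}

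In this section we assume \eqref{e:H}, and constants depend only on $n,\kappa,v$. We call $B_s(x)$ \emph{admissible} if $x\in B_{2R}(o)$ and $s\le s_0R$. On a Ricci-flat manifold with $\mathrm{AVR}\ge v$, every ball is admissible for a suitable $R$. We begin with the localization of the contact set.

\begin{proposition}\label{prop:contact}
Let $B_s(x)$ be admissible, and rescale the metric so that $s=1$. Let $\Phi$ be given by Theorem \ref{th:barrier} and set $\mu=512(1+K_0)$. Suppose that $w\in C^2(B_1(x))$ satisfies
\[
w\ge0,\qquad\Mm w\le f,\qquad w(x)+\|f\|_{L^n(B_1(x))}\le1 .
\]
Let $p\in\overline{B_{1/32}(x)}$, and let $z$ be a minimum point of $w+\Phi+\frac\mu2d_p^2$ on $\overline{B_{1/2}(x)}$. Then
\[
z\in B_{1/8}(x),\qquad w(z)\le C,\qquad\rr(z)\ge\sigma,
\]
where $\sigma=\sigma(n,\kappa,v)>0$.
\end{proposition}

\begin{proof}
The function being minimized is at most $\frac54(1+K_0)$ at $x$. Outside $B_{1/8}(x)$ we have $d_p\ge3/32$, so there it is at least $\frac94(1+K_0)$. This proves the first two assertions. The function $\frac\mu2d_p^2$ is $\mu$-Lipschitz on $B_{1/2}(x)$, and $\Mm(w+\Phi)\le f-V$. The third assertion follows from Lemma \ref{lem:contact} on $B_{1/4}(z)$.
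\end{proof}

\subsection{ABP inequality}
We now apply Cabr\'e's transport argument \cite{Cabre,Kim} to the geodesics issuing from these contact points.

\begin{proof}[Proof (of Theorem \ref{th:ABP})]
We may assume that $f>0$ on $\Omega$, that $\sup_{\partial\Omega}u=0$, and that $m=\sup_\Omega u$ is positive and attained at $x\in\Omega$. Let $\delta\in(0,1)$ be a small constant, to be chosen. The inequality is invariant under rescaling the metric and under multiplying $u$ and $f$ by a positive constant. We may therefore assume that
\[
\vol(\Omega)=\int_\Omega f^n=\delta,
\]
and it suffices to show that $m\le C$.

Extend $f$ by zero. Set $w=m\chi(1-u/m)$ in $\Omega$ and $w=m/4$ elsewhere. Then $w\in C^2(M)$ is nonnegative, $w(x)=0$ and $\Mm w\le f$. Put $W=w+\Phi$ on $B_1(x)$. Let $\mathcal A$ be the compact set of all the minimum points in Proposition \ref{prop:contact}, as $p$ ranges over $\overline{B_{1/32}(x)}$, and consider the transport map
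\[
\mathcal T(z)=\exp_z\big(\mu^{-1}\nabla W(z)\big).
\]

Let $z\in\mathcal A$ correspond to $p$. Since $d_p^2$ is touched from below at $z$ by a $C^2$ function, $z$ is not in the cut locus of $p$ \cite[Proposition 2.5]{CMS}. The first and second order conditions at a minimum give
\[
\mathcal T(z)=p,\qquad S:=\mu^{-1}\nabla^2W(z)+\nabla^2(d_p^2/2)(z)\ge0 .
\]
In particular $\mathcal T(\mathcal A)\supset B_{1/32}(x)$. By \cite{Cabre}, the Jacobian of $\mathcal T$ at $z$ is $\det S$ times the Jacobian of $\exp_z$ at $\mu^{-1}\nabla W(z)$. The latter is at most $1$, by Bishop's inequality.

Since $\rr(z)\ge\sigma$, balls of a small fixed radius centered in $B_{\sigma/2}(z)$ have almost Euclidean volume. As $\Ric=0$, Anderson's theorem \cite{An} gives $|\mathrm{Rm}|\le C$ on $B_{\sigma/2}(z)$. Let $p'$ be the point at distance $\min\{d_p(z),\sigma/4\}$ from $z$ on the minimizing geodesic to $p$. Then $d_p\le\dist(p,p')+d_{p'}$, with equality at $z$. The Hessian comparison theorem for $d_{p'}$ therefore yields $\nabla^2(d_p^2/2)(z)\le Cg$. Choosing $A$ with $\tr(A\nabla^2W)=\Mm W$ at $z$, we find
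\[
\tr S\le\tr(AS)\le\mu^{-1}f(z)+C .
\]
The area formula and the arithmetic-geometric mean inequality now give
\[
v\,\omega_n32^{-n}\le\vol(B_{1/32}(x))\le\int_{\mathcal A}|\det D\mathcal T|\le C\big(\vol(\mathcal A)+\delta\big),
\]
with $C$ independent of $\delta$. If $\delta$ is small enough, it follows that $\vol(\mathcal A)>\delta=\vol(\Omega)$. Hence there is $z\in\mathcal A\setminus\Omega$, and $m/4=w(z)\le C$.
\end{proof}

\subsection{Harnack inequality}
Taking $p=x$ in Proposition \ref{prop:contact} and scaling back, we obtain the following statement. Let $B_s(x)$ be admissible, let $w\in C^2(B_s(x))$ be nonnegative with $\Mm w\le f$, and suppose that $w(x)+s\|f\|_{L^n(B_s(x))}>0$. Then there is a point $z$ with
\begin{equation}\label{e:point}
z\in B_{s/8}(x),\qquad\rr(z)\ge\sigma s,\qquad w(z)\le C\big(w(x)+s\|f\|_{L^n(B_s(x))}\big).
\end{equation}
The choice $w\equiv1$ shows that $B_{s/8}(x)$ always contains a point where $\rr\ge\sigma s$.

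\begin{proof}[Proof (of Theorem \ref{th:harnack})]
We may assume that $R=1$ and that $F:=\|f\|_{L^n(B_2(o))}$ is positive. Put $E=\inf_{B_1(o)}u+F$. Set $\sigma_1=\sigma/8$, and let $s_1\le\min\{s_0,1/100\}$ be as in Lemma \ref{lem:chain}.

\emph{Step 1.} Let $z\in B_{7/4}(o)$ and $s\le s_1$ satisfy $\rr(z)\ge\sigma_1s$. We claim that
\begin{equation}\label{e:step1}
u(z)\le C\big(u(y)+F\big)\qquad\text{for every }y\in B_{s/8}(z).
\end{equation}
Indeed, \eqref{e:point} on $B_{s/8}(y)$ gives $z'\in B_{s/4}(z)$ with $\rr(z')\ge\sigma_1s$ and $u(z')\le C(u(y)+F)$. By Lemma \ref{lem:chain}, $z$ and $z'$ are joined by a chain of boundedly many charts \eqref{e:chart}, contained in $B_s(z)$ and of radius comparable to $s$. The Euclidean Harnack inequality in these charts gives $u(z)\le C(u(z')+F)$.

\emph{Step 2.} There is $N=N(n,\kappa,v)\ge1$ such that
\begin{equation}\label{e:step2}
u(z)\le Cs^{-N}E\qquad\text{if }z\in B_{3/2}(o),\ s\le s_1,\ \rr(z)\ge\sigma_1s .
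\end{equation}
To see this, apply \eqref{e:step1} with a point $y\in B_{s/8}(z)$ where $\rr\ge\sigma s\ge2\sigma_1s$. Then repeat with $(y,2s)$ in place of $(z,s)$, until the radius exceeds $s_1$. After at most $1+\log_2(s_1/s)$ steps we reach a point $z_*$ with
\[
\dist(z,z_*)\le s_1/4,\qquad\rr(z_*)\ge\sigma_1s_1,\qquad u(z)\le Cs^{-N}\big(u(z_*)+F\big).
\]
Given $y_0\in B_1(o)$, join $z_*$ to $o$ and $o$ to $y_0$ by minimizing geodesics. Divide this path into at most $50/s_1$ arcs of length at most $s_1/16$. Within distance $s_1/64$ of each intermediate division point, choose a point where $\rr\ge\sigma_1s_1$. Consecutive points are at distance less than $s_1/8$. Hence repeated use of \eqref{e:step1} with $s=s_1$ gives $u(z_*)\le C(u(y_0)+F)$, and \eqref{e:step2} follows.

\emph{Step 3.} We conclude with the weighted supremum argument of Krylov and Safonov. We may assume that $u$ does not vanish identically on $B_{3/2}(o)$. Let $D=3/2-\dist(o,\cdot)$, and let $y$ be a maximum point of $D^Nu$ on $\overline{B_{3/2}(o)}$. For $0<\theta\le s_1/2$ set $s=\theta D(y)$ and $m=(1-\theta)^{-N}u(y)$. On $B_s(y)$ we have $m-u\ge0$ and $\Mm(m-u)\le f$. By \eqref{e:point} there is $z\in B_{s/8}(y)$ with $\rr(z)\ge\sigma s$ and
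\[
u(y)-u(z)\le m-u(z)\le C\big((1-\theta)^{-N}-1\big)u(y)+CF .
\]
Fix $\theta$ so small that the coefficient of $u(y)$ on the right is at most $1/2$. Then \eqref{e:step2} gives
\[
u(y)\le2u(z)+CF\le CD(y)^{-N}E .
\]
Thus $D^Nu\le CE$ on $B_{3/2}(o)$. Since $D\ge1/2$ on $B_1(o)$, the theorem follows.
\end{proof}

\begin{proof}[Proof (of Corollary \ref{co:liouville})]
For the first assertion, apply \eqref{e:harnack} to $u-\inf_Mu$ and let $R\to\infty$.

For the second, we first show that every solution of $Lu=0$ satisfies
\begin{equation}\label{e:mean}
u(x)^2\le Cr^{-n}\int_{B_r(x)}u^2 .
\end{equation}
As usual, Theorem \ref{th:harnack} implies $\operatorname{osc}_{B_{s/2}(y)}u\le(1-c)\operatorname{osc}_{B_s(y)}u$ on every ball. Suppose that $u(x)\ne0$, let $y$ maximize $(r-d_x)^nu^2$ on $\overline{B_r(x)}$, and set $s=(r-d_x(y))/2$. Then $u^2\le2^nu(y)^2$ on $B_s(y)$. By the decay of the oscillation, $|u|\ge|u(y)|/2$ on $B_{c's}(y)$. Hence $r^nu(x)^2\le(2s)^nu(y)^2\le C\int_{B_r(x)}u^2$, which is \eqref{e:mean}.

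We finish with P. Li's counting argument \cite{Li}. Take a $k$-dimensional space of solutions of growth at most $d$. For large $r$, the form $G_r(u,w)=\int_{B_r(o)}uw$ is an inner product on it, and $\det G_r=O(r^{k(2d+n)})$. Set $\lambda=1+1/d$. The growth bound forces $\det G_r\ge\lambda^{-k(2d+n+1)}\det G_{\lambda r}$ for some large $r$. If $u_1,\dots,u_k$ is orthonormal for $G_{\lambda r}$, the arithmetic-geometric mean inequality gives
\[
\sum_j\int_{B_r(o)}u_j^2\ge k\lambda^{-(2d+n+1)}\ge ke^{-(n+3)}.
\]
On the other hand, $\sum_ju_j(x)^2$ is the maximum of $u(x)^2$ over the unit sphere of $G_{\lambda r}$. By \eqref{e:mean} it is at most $C(\lambda r-\dist(o,x))^{-n}$. Integrating, and using Bishop's bound for the area of spheres, we obtain
\[
k\le C\int_0^r(\lambda r-t)^{-n}t^{n-1}\,dt\le C(\lambda-1)^{1-n}=Cd^{\,n-1}.\qedhere
\]
\end{proof}

\subsection{Parabolic Harnack inequality}
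The function $\Phi$ of Theorem \ref{th:barrier} is a supersolution for all the operators \eqref{e:L} at once, so it can also be used when the coefficients depend on time. This gives the following theorem, which needs neither the sectional bound of \cite{KL} nor the condition on the distance function of \cite{KKL}.

\begin{theorem}\label{th:parabolic}
Let $(M^n,g)$ be complete and satisfy \eqref{e:H}. Let $u\in C^{2,1}(B_{2R}(o)\times(0,4R^2])$ be nonnegative, with $\Mm u\le\partial_tu\le\Mp u$. Then
\[
\sup_{B_R(o)\times[R^2,2R^2]}u\le C\inf_{B_R(o)\times[3R^2,4R^2]}u,\qquad C=C(n,\kappa,v).
\]
\end{theorem}

We write $Q_s(x,t_0)=B_s(x)\times[t_0-s^2,t_0]$. The following lemma replaces \eqref{e:point}; we decrease $\sigma$ if necessary.

\begin{lemma}\label{lem:parabolic contact}
Let $B_s(x)$ be admissible, and let $w\ge0$ satisfy $\Mm w\le\partial_tw$ on $Q_s(x,t_0)$, with $w(x,t_0)>0$. Then there is $(z,\tau)\in Q_{s/8}(x,t_0)$ such that $\rr(z)\ge\sigma s$ and $w(z,\tau)\le Cw(x,t_0)$.
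\end{lemma}

\begin{proof}
Normalize $s=1$ and $w(x,t_0)=1$, and put $W=w+\Phi$. Let $(z,\tau)$ minimize $W+\frac\mu2(d_x^2+t_0-t)$ on $\overline{Q_{1/2}(x,t_0)}$. The minimum is at most $1+K_0=\mu/512$. Hence $(z,\tau)\in Q_{1/8}(x,t_0)$ and $w(z,\tau)\le1+K_0$.

Suppose that $r:=\rr(z)/2\le1/8$. On $Q_r(z,\tau)$ we have
\[
W\ge W(z,\tau)-2\mu r,\qquad\Mm W-\partial_tW\le-m,\qquad m:=(3r)^{-1-\gamma}.
\]
With $\xi$ and $C_1$ as in the proof of Lemma \ref{lem:local}, the function
\[
\widetilde W=W+\frac{m}{C_1+2}\big(|\xi|^2+\tau-t\big)
\]
satisfies $\Mm\widetilde W<\partial_t\widetilde W$. Its minimum over $\{|\xi|\le r/2\}\times[\tau-r^2,\tau]$ is therefore attained on the parabolic boundary. Comparing with the value at $(z,\tau)$ gives $mr^2\le C\mu r$, that is, $r^\gamma\ge c$.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{th:parabolic})]
We may assume that $R=1$ and $u>0$. Let $E$ be the infimum of $u$ on $B_1(o)\times[3,4]$, and choose $\sigma_1$ and $s_1$ as in the proof of Theorem \ref{th:harnack}.

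Let $z\in B_{7/4}(o)$ and $s\le s_1$ satisfy $\rr(z)\ge\sigma_1s$. Let $y\in B_{s/8}(z)$, and let $1/2\le\tau\le t-s^2$ with $t\le4$. Then
\begin{equation}\label{e:pstep1}
u(z,\tau)\le Cu(y,t),
\end{equation}
where $C$ depends also on an upper bound for $(t-\tau)/s^2$. Indeed, Lemma \ref{lem:parabolic contact} on $Q_{s/8}(y,t)$ gives a point $(z',\tau')$ with
\[
z'\in B_{s/4}(z),\qquad\rr(z')\ge\sigma_1s,\qquad\tau+s^2/2\le\tau'\le t,\qquad u(z',\tau')\le Cu(y,t).
\]
The Euclidean parabolic Harnack inequality \cite{KS}, applied along the curve of Lemma \ref{lem:chain}, then yields $u(z,\tau)\le Cu(z',\tau')$.

Now let $z\in B_{3/2}(o)$, $\tau\in[1/2,2]$ and $(y_0,t_0)\in B_1(o)\times[3,4]$. Apply \eqref{e:pstep1} along the chain from $z$ to $y_0$ constructed in Step 2 above, advancing time at each step by the square of the current radius. The total time used is at most $2s_1^2+50s_1<1$. We can therefore lengthen the last step, whose radius is $s_1$, so as to arrive at time $t_0$. It follows that
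\begin{equation}\label{e:pstep2}
u(z,\tau)\le Cs^{-N}E\qquad\text{if }(z,\tau)\in B_{3/2}(o)\times[1/2,2],\ s\le s_1,\ \rr(z)\ge\sigma_1s .
\end{equation}

Finally, set $D(y,t)=\min\{3/2-\dist(o,y),\sqrt{t-1/2}\}$, and let $(y,t)$ maximize $D^Nu$ on $\overline{B_{3/2}(o)}\times[1/2,2]$. For $0<\theta\le s_1/2$ and $s=\theta D(y,t)$, we have $D\ge(1-\theta)D(y,t)$ on $Q_s(y,t)$. Hence $u\le m:=(1-\theta)^{-N}u(y,t)$ there. Lemma \ref{lem:parabolic contact}, applied to $m-u$, gives $(z,\tau)\in Q_{s/8}(y,t)$ with $\rr(z)\ge\sigma s$ and
\[
u(y,t)-u(z,\tau)\le C\big((1-\theta)^{-N}-1\big)u(y,t).
\]
For $\theta$ small this implies $u(y,t)\le2u(z,\tau)$, and \eqref{e:pstep2} shows that $D^Nu\le CE$. Since $D\ge1/2$ on $B_1(o)\times[1,2]$, the proof is complete.
\end{proof}

\end{document}
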